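\documentclass[11pt,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Epi}{\mathrm{Epi}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\fix}{\mathsf{fix}}
\newcommand{\cyc}{\mathsf{cyc}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\OO}{\mathcal{O}}

\title{The Topological Type of a Random Covering Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two covers of a closed orientable surface $\Sigma_g$ have the same topological type if they lie in one orbit of the mapping class group. Covers with symmetric or alternating monodromy have been classified when the genus is large in terms of the degree. We treat the opposite regime, in which the genus is fixed and the degree $n$ tends to infinity.

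We prove that for every $g\ge4$, almost all covers with monodromy group $S_n$ belong to just two types, distinguished by the Schur invariant. The same holds for $A_n$ when $g\ge18$. Along the way we show that for $g\geq5$ a random cover has trivial monodromy along some non-separating simple closed curve. As an application, a random Heegaard splitting of fixed genus $g\ge18$ has an $A_n$-quotient with probability at least $1-e^{-1}-o(1)$. The value $1-e^{-1}$ is the one found by Dunfield and Thurston in the limit of infinite genus.
\end{abstract}

\tableofcontents

\section{Introduction}

Write $\Sigma_g$ for the closed orientable surface of genus $g\ge2$, and
\[
\Gamma_g=\left\langle a_1,b_1,\ldots,a_g,b_g\,\middle|\,[a_1,b_1]\cdots[a_g,b_g]\right\rangle
\]
for its fundamental group. Through monodromy, the covers of $\Sigma_g$ with $n$ numbered sheets are the points of
\[
\X_{g,n}=\Hom(\Gamma_g,S_n).
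\]
Two covers have the same \emph{topological type} if an orientation-preserving homeomorphism of $\Sigma_g$ pulls one back to a cover isomorphic to the other. Types are thus the orbits of $\Aut^+(\Gamma_g)\times S_n$ on $\X_{g,n}$, where $\Aut^+$ denotes the orientation-preserving automorphisms. They also index the connected components of the moduli space of unramified degree-$n$ covers of curves of genus $g$. Classifying them is an old problem, which Nielsen solved for cyclic covers.

The first invariant of a cover $\phi$ is its monodromy group $\phi(\Gamma_g)$. For the second, fix a central double cover $\widetilde S_n\to S_n$ in which lifts of disjoint transpositions anticommute, and lift the generators arbitrarily. The \emph{Schur invariant} $\omega(\phi)\in\Z/2$ is defined by
\[
\prod_{i=1}^g\left[\widetilde{\phi(a_i)},\widetilde{\phi(b_i)}\right]=(-1)^{\omega(\phi)}.
\]
If the monodromy group is $S_n$ or $A_n$ and $n\ge8$, this is the image of the fundamental class in the second homology of that group. Dunfield and Thurston \cite{DT} showed that there are then no further invariants, provided that $g$ is large enough in terms of $n$. Their argument begins by assuming that $g$ exceeds the order of the group.

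In this paper the genus is fixed and $n\to\infty$. As far as we know, it was open in every genus whether any single type contains a proportion of the covers that stays bounded away from zero. We determine the type of almost every cover.

\subsubsection*{Giant orbits}

We write $\Epi(\Gamma_g,G)$ for the set of surjective homomorphisms from $\Gamma_g$ to $G$.

\begin{thm}\label{thm:sym}
Fix $g\ge4$. There are two $\Aut^+(\Gamma_g)$-orbits in $\Epi(\Gamma_g,S_n)$, one for each value of $\omega$, each of which contains a proportion $\frac12-o(1)$ of $\Epi(\Gamma_g,S_n)$ as $n\to\infty$.
\end{thm}

For alternating groups we need a larger genus. We also treat several covers at once, taking the Schur invariant in each coordinate.

\begin{thm}\label{thm:alt}
Fix $g\ge18$ and $k\ge1$, and let $G=A_{n_1}\times\cdots\times A_{n_k}$ with $n\le n_j\le2n$. There are $2^k$ orbits of $\Aut^+(\Gamma_g)$ in $\Epi(\Gamma_g,G)$, one for each $\omega\in(\Z/2)^k$, each of which contains a proportion $2^{-k}-o(1)$ of $\Hom(\Gamma_g,G)$ as $n\to\infty$.
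\end{thm}

\begin{cor}\label{cor:four}
Fix $g\ge18$. As $n\to\infty$, a uniformly random $\phi\in\X_{g,n}$ has one of four topological types with probability tending to $1$. Two of them have limiting probability $\frac12(1-4^{-g})$ and two have limiting probability $\frac12 4^{-g}$. With probability tending to $1$, the cover extends over some handlebody bounded by $\Sigma_g$ if and only if $\omega(\phi)=0$.
\end{cor}

Our method does not reach $g=2,3$ in Theorem \ref{thm:sym}. We have not tried to optimize the constant $18$.

\subsubsection*{Simple loops in the kernel}

The main step towards these theorems is to find simple closed curves with trivial monodromy.

\begin{thm}\label{thm:loop}
Fix $g\ge5$. The probability that the kernel of a uniformly random $\phi\in\X_{g,n}$ contains no non-separating simple closed curve is at most $n^{\frac{13}{6}-\frac g2+o(1)}$.
\end{thm}

Any given non-separating simple closed curve lies in the kernel with probability about $1/n!$, and the number of simple closed geodesics grows polynomially in their length. So the shortest curve provided by Theorem \ref{thm:loop} typically has length at least a power of $n!$.

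\subsubsection*{Random Heegaard splittings}

Fix a finite symmetric generating set of the mapping class group of $\Sigma_g$ that contains the identity. Let $M_L$ be the $3$-manifold obtained by gluing two handlebodies along a product of $L$ independent uniformly random generators. For a finite group $Q$, let $p(Q,g)$ be the limit as $L\to\infty$ of the probability that $\pi_1(M_L)$ maps onto $Q$. Dunfield and Thurston \cite{DT} introduced this model and computed $\lim_{g\to\infty}p(Q,g)$ for non-abelian simple $Q$. For $Q=A_n$ with $n\ge8$ the limit is $1-e^{-1}$. In any one genus, their method applies to only finitely many $Q$. We obtain the corresponding lower bound in fixed genus.

\begin{thm}\label{thm:heegaard}
Fix $g\ge18$ and $r\ge1$. There are random variables $Z_n$, each at most the number of normal subgroups of $\pi_1(M_L)$ with quotient $A_n$, such that as $L\to\infty$ and then $n\to\infty$, the variables $Z_{n+1},\ldots,Z_{n+r}$ converge in law to independent Poisson variables of mean $1$. In particular,
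\[
\liminf_{n\to\infty}p(A_n,g)\ge1-e^{-1}.
\]
Moreover, for every $N$, the probability that $\pi_1(M_L)$ maps onto $A_n$ for some $n\ge N$ tends to $1$ as $L\to\infty$.
\end{thm}

We do not prove a matching upper bound, since orbits other than the giant ones could contribute further quotients.

\subsection{Related works I: Random covers}

Liebeck and Shalev \cite{LiS} proved that the monodromy group of a random cover contains $A_n$ with probability tending to $1$. Magee and Puder \cite{MP} then found a way to integrate over $\X_{g,n}$, and used it to compute the expected number of fixed points of a given element of $\Gamma_g$. Their method prescribes a part of the cover and expands the surface relation in irreducible characters. The characters of large degree are then controlled through the zeta function of $S_n$. It has since led to results on spectral gaps and strong convergence \cite{MNP,MPvH}.

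One step of our argument resembles that method. In \cite{MP} the prescribed part has bounded size, and the resulting integrals are evaluated in Gelfand--Tsetlin bases. We prescribe the whole cover over a torus with holes, and for this choice Schur orthogonality suffices. The zeta function now gives an $L^2$ bound, which transfers questions about arbitrary invariant subsets of $\X_{g,n}$ to a free group.

\subsection{Related works II: Stable classification and branched covers}

Edmonds \cite{Edm} classified free actions of abelian and metacyclic groups on surfaces. Livingston \cite{Liv85} showed that for any finite group the class in $H_2$ is a complete invariant up to adding trivial handles, and Dunfield and Thurston \cite{DT} obtained the classification in large genus. The handle moves in \S\ref{sec:rows} come from this circle of ideas. Finite quotients of $\Gamma_g$ that kill no simple loop were studied in \cite{Liv00}.

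For covers with simple branch points and monodromy group $S_n$, the classification holds in every genus and degree. This is a theorem of Gabai and Kazez \cite{GK}, and it is an essential input here. It does not apply to unramified covers, where there are no branch points to move.

\subsection{Related works III: Free groups and compact groups}

Wiegold's conjecture asserts that for $r\ge3$ and a finite simple group $Q$, the group $\Aut(\mathbf F_r)$ is transitive on $\Epi(\mathbf F_r,Q)/\Aut(Q)$. Gilman \cite{Gil} studied the orbit of the redundant generating tuples, and Pak \cite{Pak} showed that it contains almost all tuples. The reason is that two random elements already generate $Q$, so the others can be changed at will. The surface relation rules out this argument. Theorem \ref{thm:alt} is the surface analog of Pak's theorem for alternating groups. For general simple groups one cannot classify \emph{all} epimorphisms in fixed genus by $H_2$, because Funar and Lochak \cite{FL} constructed infinitely many finite simple characteristic quotients of surface groups.

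For compact Lie groups, the corresponding statement is the ergodicity theorem of Goldman \cite{Gol} and Pickrell and Xia \cite{PX}. From \cite{Gol} we borrow the idea of averaging over commuting Dehn twists.

\subsection{Structure of the proofs}

The proofs have a topological part and an analytic part, which are combined in \S\ref{sec:proofs}.

In \S\ref{sec:handles} we classify covers that are trivial over some handles. One trivial handle can imitate a pair of simple branch points, so \cite{GK} applies and settles the case of $S_n$. In $A_n$ there are no transpositions. There we use more trivial handles to move the cover into a copy of $S_{n-2}$ inside $A_n$.

In \S\ref{sec:transport} we produce the trivial handles, using the character estimates of \S\ref{sec:background}. Let $B$ be an invariant set of covers, let $a$ and $b$ be simple closed curves meeting once, and consider the density of $B$ given the monodromy along $a$. Suppose that some power of $\phi(b)$ is a short cycle $c$. Then a power of the Dehn twist about $b$ replaces $\phi(a)$ by $c\,\phi(a)$. Isolating a cycle by taking powers is a classical device; see \cite{Dix}. The difficulty is that this condition on $\phi(b)$ is rare, and about $n$ steps are needed to reach $\phi(a)=1$. So we have to show that the condition is very nearly independent of $B$, although we know nothing about $B$ except its invariance.

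To do this, we twist about $g-1$ disjoint curves that cross $b$ and miss $a$. This multiplies $\phi(b)$ by powers of $g-1$ permutations, which are independent in the free group model. Each twist reduces the correlation between $B$ and any function of $\phi(b)$ by a factor of about $n^{-1/2}$. Three twists are enough to make the total error over all steps small.

\subsection{Notation}

Permutations act on the left, and $[a,b]=aba^{-1}b^{-1}$. We write $\fix(z)$ and $\cyc(z)$ for the numbers of fixed points and of cycles of $z$. Expectations and $L^2$ norms on finite sets refer to the uniform probability measure. We often treat two cases together:
\begin{itemize}
\item the \emph{symmetric case}, where $G=G_1=S_n$, $k=1$ and $p=2$;
\item the \emph{alternating case}, where $G=G_1\times\cdots\times G_k$ with $G_j=A_{n_j}$ and $n\le n_j\le2n$, and $p=3$.
\end{itemize}
The integer $n$ is always large. Implied constants and $o(1)$ terms depend only on $g$ and $k$, unless indicated otherwise.

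We use Hall's lemma \cite{Hall} in the following form. A subgroup of a product of non-abelian finite simple groups that maps onto each factor is proper if and only if its projection to some two factors is the graph of an isomorphism. Together with Dixon's theorem \cite{Dix} that almost all pairs generate $A_n$, it shows that $G$ is $2$-generated in the alternating case.

\section{Covers with trivial handles}\label{sec:handles}

\subsection{Rows and moves}\label{sec:rows}

Let $G$ be a finite group. A \emph{row} of length $h$ is a sequence $\alpha=(a_1,b_1)\cdots(a_h,b_h)$ of pairs of elements of $G$. Put $\partial\alpha=\prod_i[a_i,b_i]$, and let $\langle\alpha\rangle$ be the subgroup generated by the entries. The row is \emph{closed} if $\partial\alpha=1$. Closed rows of length $h$ are the elements of $\Hom(\Gamma_h,G)$.

Write $\alpha\approx\alpha'$ if the two rows differ by an automorphism of the free group $\mathbf F_{2h}$ that fixes the product of commutators. This relation is compatible with concatenation. By the Dehn--Nielsen--Baer theorem \cite[Ch.~8]{FM}, every element of $\Aut^+(\Gamma_h)$ is induced by a homeomorphism fixing a disc around the base point. So the classes of closed rows are exactly the $\Aut^+(\Gamma_h)$-orbits. The Schur invariant of closed rows is preserved by $\approx$ and is additive under concatenation.

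Each of the following substitutions is a change of free basis that preserves $\partial$, as one checks by multiplying out:
\begin{align}
(a,b)&\approx(a,ba)\approx(ab,b)\approx(b^{-1},bab^{-1}),\label{eq:M1}\\
\alpha\beta&\approx\beta\,(z^{-1}\alpha z),&&z=\partial\beta,\label{eq:M2}\\
(a,b)(a',b')&\approx(aza^{-1},ab'a^{-1})(a,b'b),&&z=ba^{-1}b^{-1}a'.\label{eq:M3}
\end{align}
By \eqref{eq:M1} we have $(u,1)\approx(1,u)$. More generally, by the Euclidean algorithm, any pair generating a cyclic group is equivalent to a pair $(1,u)$. By \eqref{eq:M2}, a closed row can be moved past any other row without changing either. Taking $z=1$ in \eqref{eq:M3} gives
\begin{equation}\label{eq:split}
(1,ab'a^{-1})(a,b'b)\approx(a,b)(bab^{-1},b').
\end{equation}

\begin{lem}\label{lem:slide}
For every row $\beta$, every $u\in G$ and every $w\in\langle\beta\rangle$, we have $(1,u)\beta\approx(1,wu)\beta$.
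\end{lem}

\begin{proof}
The elements $w$ for which this holds for all $u$ form a subgroup $W$, which depends only on the class of $\beta$. By \eqref{eq:M3} and \eqref{eq:M2},
\[
(1,u)(a,b)\approx(a,b)(1,bu)\approx(1,bu)(a,b).
\]
So $W$ contains the second entry of the first pair of any row equivalent to $\beta$. By \eqref{eq:M2}, any pair $(a_i,b_i)$ of $\beta$ can be brought to the front unchanged, and by \eqref{eq:M1} it can then be replaced by $(a_i,b_ia_i)$. Hence $W$ contains $b_i$ and $a_i$.
\end{proof}

\begin{lem}\label{lem:torus}
Let $\tau\in G$ be an involution, let $u,v$ commute with $\tau$, and suppose that $v$ has odd order. If $\langle\tau,\beta\rangle=G$, then
\[
(\tau,vu)(1,1)\beta\approx(\tau,u)(1,1)\beta.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:slide} and \eqref{eq:split}, the left side is equivalent to $(1,v)(\tau,vu)\beta\approx(\tau,u)(\tau,v)\beta$. The group $\langle\tau,v\rangle$ is cyclic, so $(\tau,v)\approx(1,v')$ for some $v'$. Lemma \ref{lem:slide} turns this pair into $(1,1)$.
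\end{proof}

\subsection{A trivial handle as a pair of branch points}

A branched covering of degree $m$ is \emph{simple} if every point has at least $m-1$ preimages. It is \emph{primitive} if its source is connected and it induces a surjection of fundamental groups.

\begin{thm}[Gabai--Kazez \cite{GK}]\label{thm:GK}
Let $f,f'\colon M\to N$ be primitive simple branched coverings of the same degree between closed connected oriented surfaces. Then there are homeomorphisms $\tilde\theta$ of $M$ and $\theta$ of $N$, with $\theta$ homotopic to the identity, such that $f\circ\tilde\theta=\theta\circ f'$.
\end{thm}

\begin{lem}\label{lem:GK}
Let $K$ be a finite group, and regard a transposition $\tau\in S_m$ as an element of $S_m\times K$. Let $\alpha,\alpha'$ be closed rows of length $h\ge1$ in $S_m\times K$ with the same $K$-component. Suppose that the $S_m$-component of each of them, together with $\tau$, generates $S_m$. Then
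\[
(\tau,1)\alpha\approx(\tau,u)\alpha'
\]
for some $u\in S_m\times K$ commuting with $\tau$.
\end{lem}

\begin{proof}
We may assume that the $K$-component generates $K$. The group $\langle\tau,\alpha\rangle$ contains every transposition, so it is all of $S_m\times K$. Hence every conjugate of $(\tau,1)\alpha$ is equivalent to it, by an inner automorphism of $\Gamma_{h+1}$.

Remove from $\Sigma_{h+1}$ an annulus parallel to the curve $a_1$. What remains is a copy $Y$ of $\Sigma_h$ with two discs removed, and $\pi_1(Y)$ is generated by all the standard generators except $b_1$. Restrict the homomorphisms $(\tau,1)\alpha$ and $(\tau,1)\alpha'$ to $Y$. Their $K$-components extend to the same unramified $K$-cover of $\Sigma_h$. Their $S_m$-components extend to simple branched coverings of $\Sigma_h$ of degree $m$, with one branch point in each disc.

Both branched coverings have monodromy group $S_m$, so they are connected and have no proper intermediate cover. As they are ramified, they factor through no nontrivial unramified cover, and so they are primitive. Their sources have the same genus by the Riemann--Hurwitz formula.

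Let $\theta$ be given by Theorem \ref{thm:GK}. It permutes the two branch points, and after an isotopy relative to these points it permutes the two discs. Its restriction to $Y$ then extends over the annulus to an orientation-preserving homeomorphism of $\Sigma_{h+1}$. On $Y$, it pulls the first $S_m$-cover back to the second. It preserves the $K$-cover up to isomorphism, since it is homotopic to the identity of $\Sigma_h$. Therefore $(\tau,1)\alpha$ is equivalent to a homomorphism that agrees with $(\tau,1)\alpha'$ on $\pi_1(Y)$. This homomorphism has the form $(\tau,u)\alpha'$, and the surface relation gives $[\tau,u]=1$.
\end{proof}

In the symmetric case, put $\tau=(1\,2)$, $\tau'=(3\,4)$ and $\gamma=(1\,2\,\cdots\,n)$. For $\omega\in\{0,1\}$, let $\OO_\omega\subset\Epi(\Gamma_g,S_n)$ be the orbit of
\[
(\tau,\tau'^{\,\omega})(1,\gamma)(1,1)^{g-2}.
\]
Its Schur invariant is $\omega$.

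\begin{prop}\label{prop:symend}
Let $g\ge3$. Let $\psi$ be a closed row of length $g-1$ with $\langle\psi\rangle\supseteq A_n$, and suppose that $\langle u,\psi\rangle=S_n$. Then $(1,u)\psi\in\OO_0\cup\OO_1$.
\end{prop}

\begin{proof}
The hypotheses give $\tau u^{-1}\in\langle\psi\rangle$. So $(1,u)\psi\approx(1,\tau)\psi\approx(\tau,1)\psi$ by Lemma \ref{lem:slide}. By Lemma \ref{lem:GK} with $K$ trivial, this is equivalent to $(\tau,u')(1,\gamma)(1,1)^{g-2}$ for some $u'$ commuting with $\tau$. Such an element is a product of $3$-cycles disjoint from $\tau$, times one of $1,\tau,\tau',\tau'\tau$. Lemma \ref{lem:torus} removes the $3$-cycles, and \eqref{eq:M1} removes $\tau$.
\end{proof}

\subsection{Alternating groups}

Now consider the alternating case. Choose generators $\gamma_1,\gamma_2$ of $G$ and put
\[\Pi=(1,\gamma_1)(1,\gamma_2).
\]
By Lemma \ref{lem:slide}, in a row containing $\Pi$ any further pair $(1,u)$ can be replaced by any other pair of this form.

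Let $H\le G$ be the subgroup that fixes the points $n_j-1$ and $n_j$ in the $j$th coordinate, for every $j$. Embed $S_{n_j-2}$ in $G_j$ by multiplying odd permutations by $(n_j-1\ \,n_j)$. Let $\tau_j,\tau_j'$ be the images of $(1\,2)$ and $(3\,4)$.

We need two consequences of the fact that lifts of disjoint transpositions anticommute. First, the lifts of $\tau_j$ and $\tau_j'$ anticommute. Second, even permutations with disjoint supports have commuting lifts.

For $\omega\in(\Z/2)^k$, let $\sigma_\omega$ be the pair whose $j$th coordinate is $(\tau_j,\tau_j')$ if $\omega_j=1$, and $(1,1)$ otherwise. Let $\OO_\omega\subset\Epi(\Gamma_g,G)$ be the orbit of $\sigma_\omega(1,1)^{g-3}\Pi$. Its Schur invariant is $\omega$.

\begin{lem}\label{lem:twofixed}
If $\alpha$ is a closed row of length $h\ge1$ in $H$ with Schur invariant $\omega$, then
\[
\alpha(1,1)^2\Pi\approx\sigma_\omega(1,1)^{h+1}\Pi.
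\]
If $\omega=0$, the same holds whenever the entries of $\alpha$ have any two common fixed points in each coordinate.
\end{lem}

\begin{proof}
We change one coordinate $j$ at a time. Let $\alpha'$ be obtained from $\alpha$ by replacing its $j$th coordinate with that of $\sigma_\omega(1,1)^{h-1}$. Let $\gamma\in G_j$ be the image of the cycle $(1\,2\,\cdots\,n_j-2)$. Turn the two spare pairs into $(\tau_j,1)$ and $(1,\gamma)$, and apply Lemma \ref{lem:GK} in $S_{n_j-2}\times K$ with $K=\prod_{i\ne j}G_i$. This gives
\[
\alpha(1,1)^2\Pi\approx(\tau_j,1)\alpha(1,\gamma)\Pi\approx(\tau_j,u)\alpha'(1,\gamma)\Pi\approx(\tau_j,u)\alpha'(1,1)\Pi .
\]
The group $K$ is generated by elements of order $3$. So, as in Proposition \ref{prop:symend}, Lemma \ref{lem:torus} and \eqref{eq:M1} reduce $u$ to $1$ or $\tau_j'$. The second case is impossible, because $\alpha$ and $\alpha'$ have the same Schur invariant. Hence $\alpha(1,1)^2\Pi\approx\alpha'(1,1)^2\Pi$. Doing this for every $j$ proves the first assertion. The second follows by renumbering the points, since $\sigma_0=(1,1)$ and the generators in $\Pi$ were arbitrary.
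\end{proof}

\begin{prop}\label{prop:altend}
Let $g\ge18$, and let $\psi$ be a closed row of length $4$ with $\langle\psi\rangle=G$. Then $\psi(1,1)^{g-4}\in\OO_{\omega(\psi)}$.
\end{prop}

\begin{proof}
We may assume $g=18$. By Lemma \ref{lem:slide} we may replace the last two pairs by $\Pi$. For rows of length at most $16$, write $\alpha\simeq\alpha'$ if they become equivalent when each is padded with pairs $(1,1)$ to length $16$ and followed by $\Pi$. We must show that $\psi\simeq\sigma_{\omega(\psi)}$.

Within the length bound, we may insert or delete pairs $(1,u)$ and $(u,1)$. By \eqref{eq:split} we may also \emph{split} a pair $(a,b'b)$ into $(a,b)(bab^{-1},b')$. In a row of length at most $14$, we may apply Lemma \ref{lem:twofixed} to a closed subrow.

Call an element of $G$ \emph{small} if it moves $O(1)$ points in each coordinate. Only a bounded number of operations will be performed, so the implied constant stays absolute. Every element of $G$ agrees with some small element of $G$ on any prescribed set of $O(1)$ points.

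\emph{Step 1: any pair $(a,b)$ can be replaced by $(a,b_1)(z,w)$, with $b_1\in H$ and $z,w$ small.} Write $b=b_2b_1$ with $b_2$ small and $b_1\in H$, and split the pair into $(a,b_1)(b_1ab_1^{-1},b_2)$. By \eqref{eq:M1}, the second pair is equivalent to a pair $(z,v_0)$ with $z=b_2^{-1}$. Write $v_0=wv$, where $w$ is small and, in each coordinate, $v$ fixes every point moved by $z$ and two further points. Split $(z,wv)$ into $(z,v)(z,w)$. The pair $(z,v)$ is closed, has Schur invariant $0$, and has two common fixed points in each coordinate. Lemma \ref{lem:twofixed} deletes it.

\emph{Step 2: separating the small pairs.} By \eqref{eq:M1}, the pair $(a,b_1)$ is equivalent to one with first entry $b_1^{-1}\in H$. Applying Step 1 to it, we see that $(a,b)$ can be replaced by a pair in $H$ followed by two small pairs. Do this for all four pairs of $\psi$; the length never exceeds $13$. Then use \eqref{eq:M2} to move the pairs in $H$ to the front, which only conjugates the small pairs. We obtain $\psi\simeq\alpha\beta$, where $\alpha$ is a row of length $4$ in $H$ and $\beta$ is a row of length $8$ with small entries.

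\emph{Step 3: closing both parts.} The element $(\partial\alpha)^{-1}=\partial\beta$ is small and lies in $H$. Every element of $A_m$ with $m\ge5$ is a commutator in $A_m$ \cite{Ore}, so $\partial\beta=[x,y]$ with $x,y\in H$ small. The row $\alpha(x,y)$ is then closed.

In any coordinate, we may multiply $x$ and $y$ by copies of $\tau_j$ and $\tau_j'$ placed on six points that are fixed by $x$ and $y$ and differ from $n_j-1,n_j$. This preserves $[x,y]$ and changes the sign of the lifted commutator. So we may assume that $\alpha(x,y)$ has Schur invariant $\omega(\psi)$.

Insert $(x,1)$ between $\alpha$ and $\beta$ and split it, to get
\[
\psi\simeq\alpha(x,y)\cdot(yxy^{-1},y^{-1})\beta .
\]
This row has length $14$ and is a concatenation of two closed rows. The second has small entries and Schur invariant $0$, so Lemma \ref{lem:twofixed} deletes it. The first lies in $H$, so Lemma \ref{lem:twofixed} replaces it by $\sigma_{\omega(\psi)}$.
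\end{proof}

\section{Background and preliminary character estimates}\label{sec:background}

\subsection{Counting homomorphisms}

For a finite group $G$, let $\zeta^G(s)=\sum_{\chi\in\Irr G}\chi(1)^{-s}$. The formulas of Hurwitz and Frobenius (see \cite[\S3]{LiS}) state that
\begin{equation}\label{eq:hurwitz}
|\Hom(\Gamma_g,G)|=|G|^{2g-1}\zeta^G(2g-2),
\end{equation}
and that for $y_1,\ldots,y_{t+1}\in G$,
\begin{equation}\label{eq:frob}
\#\left\{w\in G^t:\ (w_1y_1w_1^{-1})\cdots(w_ty_tw_t^{-1})\,y_{t+1}=1\right\}
=|G|^{t-1}\sum_{\chi\in\Irr G}\frac{\chi(y_1)\cdots\chi(y_{t+1})}{\chi(1)^{t-1}}.
\end{equation}

The \emph{level} of $\chi\in\Irr S_m$ is the number of boxes of its Young diagram outside the first row or outside the first column, whichever is smaller. By \cite[Prop.~2.5]{LiS}, for fixed $\ell$ and $s>0$,
\begin{equation}\label{eq:level}
\sum_{\mathrm{level}(\chi)\ge\ell}\chi(1)^{-s}=O_{\ell,s}(m^{-s\ell}).
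\end{equation}
Hence $\zeta^{S_m}(s)\to2$. An irreducible character of $S_m$ restricts to $A_m$ irreducibly or as a sum of two characters of equal degree, so $\zeta^{A_m}(s)\to1$. In particular, $\zeta^G(1)=O(1)$ in both of our cases.

\begin{lem}\label{lem:generic}
Fix $h\ge2$. In both cases, let $\phi\in\Hom(\Gamma_h,G)$ be uniformly random. With probability tending to $1$, the image of $\phi$ contains $A_n$ in the symmetric case and equals $G$ in the alternating case. Moreover, $\omega(\phi)$ is asymptotically uniform on $(\Z/2)^k$.
\end{lem}

\begin{proof}
The first assertion for $S_n$ is \cite[Thm.~1.12]{LiS}. By \eqref{eq:hurwitz}, a proportion $4^{-h}+o(1)$ of the homomorphisms to $S_m$ land in $A_m$, so it also holds for $A_m$. In a product the coordinates of $\phi$ are independent, and two of them differ by an isomorphism with probability at most $n_j!/|\Hom(\Gamma_h,A_{n_j})|=o(1)$. Hall's lemma now gives surjectivity.

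For the last assertion it suffices to treat one factor $Q=S_m$ or $A_m$, with double cover $\widetilde Q$. A homomorphism has $2^{2h}$ lifts to $\widetilde Q$ if $\omega=0$, and none otherwise. By \eqref{eq:hurwitz}, the probability that $\omega=0$ is therefore
\[
\frac{\zeta^{\widetilde Q}(2h-2)}{2\,\zeta^Q(2h-2)}.
\]
By Schur's classification \cite{HH}, the characters of $\widetilde Q$ that do not factor through $Q$ number $e^{O(\sqrt m)}$, and for large $m$ each has degree at least $2^{m/3}$. So the probability tends to $\frac12$.
\end{proof}

\subsection{Characters of random powers}

We use the following consequence of a theorem of Larsen and Shalev \cite[Thm.~1.3]{LaS}. For every $\varepsilon>0$ there is $\delta>0$ such that for all large $m$, all $z\in S_m$ and all $\chi\in\Irr S_m$,
\begin{equation}\label{eq:LS}
\fix(z)\le m^{1-\varepsilon}\quad\Longrightarrow\quad|\chi(z)|\le\chi(1)^{1-\delta}.
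\end{equation}

\begin{lem}\label{lem:ratio}
For $\varepsilon>0$, $z\in S_m$ and $\chi\in\Irr S_m$ with $\chi(1)>1$,
\[
\frac{|\chi(z)|}{\chi(1)}\ll_\varepsilon\frac{1+\fix(z)}{m^{1-\varepsilon}}.
\]
\end{lem}

\begin{proof}
This is trivial if $\fix(z)>m^{1-\varepsilon}$. Otherwise it follows from \eqref{eq:LS} when $\chi(1)\ge m^{1/\delta}$. In the remaining case, \eqref{eq:level} shows that the level $\ell\ge1$ of $\chi$ is bounded in terms of $\varepsilon$.

Up to the sign character, $\chi(z)$ is then one of finitely many polynomials in the numbers $c_i$ of $i$-cycles of $z$. This polynomial has degree $\ell$ when $c_i$ is given weight $i$ \cite[I.7, Ex.~14]{Mac}. The monomial $c_1^\ell$ is at most $m^{\ell-1}\fix(z)$. Every other monomial has at most $\ell-1$ factors, so it is at most $m^{\ell-1}$. Finally, $\chi(1)\gg_\ell m^\ell$ by \eqref{eq:level}.
\end{proof}

A \emph{random exponent} is a uniformly random residue modulo $(2n)!$. Put $\widehat G=S_n$ in the symmetric case, and $\widehat G=\prod_jS_{n_j}$ in the alternating case.

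\begin{lem}\label{lem:powers}
Let $x\in G$ be uniform, and let $q$ be an independent random exponent. Let $\chi=\chi_1\otimes\cdots\otimes\chi_k\in\Irr\widehat G$, and suppose that exactly $r$ of the $\chi_j$ have degree greater than $1$. Then
\[
\E\,\frac{|\chi(x^q)|}{\chi(1)}\le n^{-r+o(1)}.
\]
\end{lem}

\begin{proof}
Let $d_n(q)$ be the number of $\ell\le2n$ dividing $q$. In a uniform element of $S_m$, the expected number of points on $\ell$-cycles is $1$ for each $\ell\le m$. So for fixed $q$, each coordinate of $x^q$ has at most $2d_n(q)$ fixed points on average. The coordinates are independent, so by Lemma \ref{lem:ratio} the expectation in the statement is
\[
\ll_\varepsilon n^{-r(1-\varepsilon)}\,\E\,d_n(q)^r .
\]
If $d$ denotes the usual divisor function, then
\[
\E\,d_n(q)^r=\sum_{\ell_1,\ldots,\ell_r\le2n}\frac1{\mathrm{lcm}(\ell_1,\ldots,\ell_r)}\le\sum_{\ell\le(2n)^r}\frac{d(\ell)^r}{\ell}=n^{o(1)}.\qedhere
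\]
\end{proof}

\subsection{Permutations of order prime to $p$}

\begin{lem}\label{lem:coprime}
The proportion of elements of $S_m$ of odd order is $\gg m^{-1/2}$. The proportion of elements of $A_m$ of order prime to $3$ is $\gg m^{-1/3}$.
\end{lem}

\begin{proof}
The proportions of elements of $S_m$ of order prime to $p$ have generating function $(1-X^p)^{1/p}/(1-X)$. Its coefficients are $\prod_{i\le m/p}(1-\frac1{ip})\asymp m^{-1/p}$ \cite{ET}. If $p=3$ and each permutation is weighted by its sign, the generating function becomes $(1+X)(1+X^3)^{-1/3}$, whose coefficients are $O(m^{-2/3})$.
\end{proof}

\section{The density of an invariant set of covers}\label{sec:transport}

\subsection{Overview of this section}

We show that an invariant set cannot be much sparser among the covers that kill $a_1$ than it is among all covers. Throughout, we are in the symmetric or the alternating case, and
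\[
g\ge p+2,\qquad t=g-1,\qquad\kappa=\frac12\left(t-p-\frac1p\right)>0 .
\]

\begin{thm}\label{thm:transport}
Let $B\subseteq\Hom(\Gamma_g,G)$ be invariant under $\Aut^+(\Gamma_g)$. In the symmetric case, assume that no element of $B$ has image in $A_n$. Then, uniformly in $B$,
\[
\frac{|B|}{|G|^{2g-1}}\le2\,\frac{|\{\phi\in B:\phi(a_1)=1\}|}{|G|^{2g-2}}+n^{-\kappa+o(1)}.
\]
\end{thm}

In \S\ref{sec:coords} we replace $B$ by a function on $G^{t+2}$ with bounded $L^2$ norm. In \S\ref{sec:averaging} we show that any such function is almost uncorrelated with every function of the monodromy along one curve. In \S\ref{sec:shrink} we use this to move the monodromy along the dual curve to the identity.

\subsection{Restricting to a torus with holes}\label{sec:coords}

Take a torus with $t+1$ parallel simple closed curves $x_0,\ldots,x_t$, and a curve $b$ crossing each of them once. Remove a disc, disjoint from $b$, from each of the $t+1$ annuli between consecutive curves. The fundamental group of the result is free on $x_0,\ldots,x_t,b$, and the boundary loops are
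\[
y_i=x_{i-1}^{-1}x_i\quad(1\le i\le t),\qquad y_{t+1}=x_t^{-1}bx_0b^{-1}.
\]
Gluing on a sphere with $t+1$ holes gives $\Sigma_g$. By van Kampen's theorem,
\begin{equation}\label{eq:pres}
\Gamma_g=\left\langle x_0,\ldots,x_t,b,w_1,\ldots,w_t\ \middle|\ (w_1y_1w_1^{-1})\cdots(w_ty_tw_t^{-1})\,y_{t+1}\right\rangle .
\end{equation}
The curve $x_0$ is simple and non-separating.

Consider the following substitutions, in which unlisted generators are fixed:
\begin{align*}
T_i\ (0\le i\le t)&:\quad b\mapsto x_ib,\qquad x_j\mapsto x_ix_jx_i^{-1}\quad(j>i);\\
R&:\quad b\mapsto bx_0;\\
U&:\quad x_j\mapsto bx_j\quad(0\le j\le t).
\end{align*}
They come from the Dehn twists about $x_i$, $x_0$ and $b$, respectively. We check directly that they extend to $\Gamma_g$. Both $R$ and $U$ fix every $y_j$. The map $T_i$ fixes $y_j$ for $j\le i$ and conjugates it by $x_i$ for $j>i$. Extend $T_i$ by $w_j\mapsto x_iw_j$ for $j\le i$ and $w_j\mapsto x_iw_jx_i^{-1}$ for $j>i$. It then conjugates the relator by $x_i$. So all these substitutions define elements of $\Aut^+(\Gamma_g)$.

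The same formulas define permutations of $G^{t+2}$. We write the points of this set as $(a,x,b)$, where $a=x_0$ and $x=(x_1,\ldots,x_t)$. Let $X\subseteq G^t$ be the set where $x_1$ and $x_2$ have opposite signs in the symmetric case, and let $X=G^t$ in the alternating case. The condition $x\in X$ is preserved by all the substitutions, since they preserve the conjugacy class of $y_2$.

\begin{defn}
A function $\Phi\colon G^{t+2}\to\R$ is \emph{admissible} if it is invariant under $T_0,\ldots,T_t,R,U$, vanishes when $x\notin X$, and satisfies $\E_{x,b}\,\Phi(a,x,b)^2\le1$ for every $a\in G$. For such a function we put
\[
\mu(a)=\E_{x,b}\,\Phi(a,x,b).
\]
\end{defn}

\begin{lem}\label{lem:admissible}
Let $B\subseteq\Hom(\Gamma_g,G)$ be invariant. In the coordinates \eqref{eq:pres}, define
\[
\Phi_B(a,x,b)=\mathbf 1_X(x)\,|G|^{1-t}\,\#\{w\in G^t:(a,x,b,w)\in B\}.
\]
Then $\Phi_B/\zeta^G(1)$ is admissible.
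\end{lem}

\begin{proof}
For fixed $(a,x,b)$, each of the automorphisms above acts bijectively on the $w$-coordinates. This gives invariance. By \eqref{eq:frob} and the bound $|\chi(y_{t+1})|\le\chi(1)$,
\[
0\le\Phi_B\le\sum_{\chi\in\Irr G}\frac{|\chi(y_1)\cdots\chi(y_t)|}{\chi(1)^{t-2}}.
\]
For fixed $a$ and uniform $x$, the elements $y_1,\ldots,y_t$ are independent and uniform. So each numerator has $L^2$ norm $1$. Since $t\ge3$, the norm of $\Phi_B(a,\cdot,\cdot)$ is at most $\zeta^G(t-2)\le\zeta^G(1)$.
\end{proof}

\subsection{Averaging over commuting twists}\label{sec:averaging}

\begin{prop}\label{prop:average}
Let $\Phi$ be admissible. Let $F(b)=\prod_{j=1}^kF_j(b_j)$, where $b_j$ is the $j$th coordinate of $b$ and each $F_j\colon G_j\to\R$ has mean $1$. Then for every $a\in G$,
\[
\big|\E_{x,b}[\Phi(a,x,b)F(b)]-\mu(a)\big|^2\le\sum_{\emptyset\ne J\subseteq\{1,\ldots,k\}}\ \prod_{j\in J}n^{-t+o(1)}\|F_j\|_2^2 .
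\]
\end{prop}

\begin{proof}
Fix $a$. The maps $T_1,\ldots,T_t$ permute the pairs $(x,b)$. They commute with each other, and their orders divide $(2n)!$. Applying first $T_t^{q_t}$, then $T_{t-1}^{q_{t-1}}$, and so on, replaces $b$ by
\[
x_1^{q_1}\cdots x_t^{q_t}\,b .
\]
Averaging over independent random exponents $q_1,\ldots,q_t$ is the orthogonal projection $P$ onto the functions of $(x,b)$ that are invariant under $T_1,\ldots,T_t$.

Put $f=F-1$. Since $\Phi$ is invariant and vanishes off $X$, the difference to be estimated equals $\langle\Phi(a,\cdot,\cdot),P(\mathbf 1_Xf)\rangle$. By the Cauchy--Schwarz inequality, its square is at most
\begin{equation}\label{eq:variance}
\|P(\mathbf 1_Xf)\|_2^2=\langle\mathbf 1_Xf,P(\mathbf 1_Xf)\rangle
=\E_{x,b,q}\left[\mathbf 1_X(x)\,f(b)\,f(x_1^{q_1}\cdots x_t^{q_t}b)\right].
\end{equation}

Condition on the $q_i$ and on the $\widehat G$-conjugacy classes of the $x_i$. This determines $\mathbf 1_X(x)$, and it makes the elements $x_i^{q_i}$ independent and uniform in their $\widehat G$-classes. By Schur's lemma, averaging over left translation by $x_i^{q_i}$ acts as a scalar on the isotypic component in $L^2(G)$ of each irreducible representation $\pi$ of $G$. That scalar is $\chi(x_i^{q_i})/\chi(1)$, where $\chi\in\Irr\widehat G$ is any character whose restriction contains $\pi$. Indeed, the constituents of the restriction are conjugate under $\widehat G$, so they all give the same scalar. Writing $f_\pi$ for the component of $f$, we find that \eqref{eq:variance} equals
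\[
\sum_\pi\|f_\pi\|_2^2\ \E_{x,q}\left[\mathbf 1_X(x)\prod_{i=1}^t\frac{\chi(x_i^{q_i})}{\chi(1)}\right].
\]

The trivial representation contributes nothing, as $f$ has mean zero. In the symmetric case the sign representation also contributes nothing, because on $X$ one of $x_1,x_2$ is odd and the sign of its random power has mean zero.

For any other $\pi$, let $J$ be the set of coordinates in which $\pi$ is nontrivial. These are exactly the coordinates in which $\chi$ has degree greater than $1$. By independence and Lemma \ref{lem:powers}, the expectation has absolute value at most $n^{-t|J|+o(1)}$. The sum of the components $f_\pi$ with a given $J$ is $\prod_{j\in J}(F_j-1)$, apart from the sign component already discarded. Its squared norm is at most $\prod_{j\in J}\|F_j\|_2^2$.
\end{proof}

\subsection{Moving one permutation to the identity}\label{sec:shrink}

In this subsection $\Phi$ is admissible, and we identify the last factor $G_k$ with a subgroup of $G$.

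\begin{prop}\label{prop:step}
Let $a\in G_k$, and let $c\in G_k$ be a $p$-cycle.
\begin{enumerate}
\item We have $|\mu(ca)-\mu(a)|\le n^{-\kappa+o(1)}$.
\item Suppose that the point $i$ lies on a cycle of $a$ of length $s\ge p$, and that
\[
c(i)=a^{p-1}(i),\qquad c(a^r(i))=a^{r-1}(i)\quad(1\le r\le p-1).
\]
Then $|\mu(ca)-\mu(a)|\le n^{-\kappa+o(1)}/s$.
\end{enumerate}
\end{prop}

In part 2, the permutation $ca$ fixes $i,\ldots,a^{p-2}(i)$ and has a cycle of length $s-p+1$ through $a^{p-1}(i)$. Its other cycles are those of $a$.

\begin{proof}
Let $D_k\subset G_k$ consist of the elements $cb'$ such that $b'$ has order prime to $p$ and support disjoint from that of $c$. For $j<k$, let $D_j\subset G_j$ consist of the elements of order prime to $p$. Put $F_j=\mathbf 1_{D_j}/\Pb(D_j)$ and $F=\prod_jF_j$. By Lemma \ref{lem:coprime},
\begin{equation}\label{eq:norms}
\|F_k\|_2^2=\Pb(D_k)^{-1}\ll n^{p+1/p},\qquad\|F_j\|_2^2\ll n^{1/p}\quad(j<k).
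\end{equation}

Choose an integer $e\equiv1\pmod p$ divisible by every $\ell\le2n$ that is prime to $p$. Then $b^e=c$ whenever $F(b)\ne0$. For such $b$, the map $U^e$ sends $(a,x_1,\ldots,x_t,b)$ to $(ca,cx_1,\ldots,cx_t,b)$. Hence
\begin{equation}\label{eq:exact}
\E_{x,b}[\Phi(a,x,b)F(b)]=\E_{x,b}[\Phi(ca,x,b)F(b)].
\end{equation}

By invariance under $T_0$ and $R$, the function $b\mapsto\E_x\Phi(a,x,b)$ is invariant under multiplication by $a$ on either side. So on the left of \eqref{eq:exact} we may replace $F_k$ by
\[
F_k^a(b)=\E_{q,q'}\,F_k(a^qba^{q'})\qquad(b\in G_k),
\]
where $q,q'$ are independent random exponents. The other factors do not change, since $a\in G_k$. Likewise, on the right we may replace $F_k$ by $F_k^{ca}$. Both new functions have mean $1$. Applying Proposition \ref{prop:average} to each side and using \eqref{eq:norms} for $j<k$, we get
\begin{equation}\label{eq:step}
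|\mu(ca)-\mu(a)|^2\le n^{-t+o(1)}\left(\|F_k^a\|_2^2+\|F_k^{ca}\|_2^2+n^{1/p}\right).
\end{equation}
Averaging does not increase norms, so part 1 follows from \eqref{eq:norms}.

For part 2, note that $n^{1/p}\ll n^{p+1/p}/s^2$. So it suffices to prove
\begin{equation}\label{eq:gain}
\|F_k^a\|_2^2+\|F_k^{ca}\|_2^2\ll\frac{\log n}{s^2\,\Pb(D_k)}.
\end{equation}
Recall that every element of $D_k$ agrees with $c$ on the support of $c$.

First put $a'=ca$ and $i'=a^{p-1}(i)$, and suppose that $a'^qba'^{q'}\in D_k$. Evaluate at $i$ and at $i'$. Since $a'$ fixes $i$ and $a^{p-2}(i)$, this gives
\[
b(i)=a'^{-q}(i'),\qquad b\big(a'^{q'}(i')\big)=a^{p-2}(i).
\]
So $b$ determines both $q$ and $q'$ modulo $s-p+1$, which is at least $s/3$. Therefore $F_k^{ca}\le9/(s^2\Pb(D_k))$ everywhere. As $F_k^{ca}$ is nonnegative with mean $1$, its squared norm obeys the same bound.

Next suppose that $a^qba^{q'}\in D_k$, and put $v=a^{q'}(i)$. Evaluating at $i$ and at $a(i)$ gives
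\[
b(v)=a^{p-1-q}(i),\qquad b(a(v))=a^{-q}(i).
\]
So $b$ and $v$ determine $q$ modulo $s$, and
\begin{equation}\label{eq:coincidence}
b(v)=a^{p-1}\big(b(a(v))\big).
\end{equation}
Let $N(b)$ be the number of points $v$ on the cycle of $a$ through $i$ that satisfy \eqref{eq:coincidence}. We have shown that $F_k^a(b)\le N(b)/(s^2\Pb(D_k))$.

Let $m$ be the degree of $G_k$, and put $r=\lceil\log n\rceil$. If $N(b)\ge3r$, then there are $r$ solutions $v$ for which the pairs $\{v,a(v)\}$ are disjoint. For $r$ given disjoint pairs, a uniform $b\in G_k$ satisfies \eqref{eq:coincidence} at all of them with probability at most $2m^r/(m-2r)^{2r}$. Hence
\[
\Pb(N\ge3r)\le\frac{m^r}{r!}\cdot\frac{2m^r}{(m-2r)^{2r}}\le\frac{2\cdot4^r}{r!},
\]
which is smaller than any fixed negative power of $n$. Since $F_k^a$ has mean $1$ and is bounded by $\Pb(D_k)^{-1}$,
\[
\|F_k^a\|_2^2\le\frac{3r}{s^2\Pb(D_k)}+\frac{\Pb(N\ge3r)}{\Pb(D_k)^2}.
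\]
This proves \eqref{eq:gain}.
\end{proof}

\begin{cor}\label{cor:mean}
For every admissible $\Phi$, we have $\left|\E_{a\in G}\,\mu(a)-\mu(1)\right|\le n^{-\kappa+o(1)}$.
\end{cor}

\begin{proof}
First let $a\in G_k$. Shorten each cycle of $a$ repeatedly, by part 2 of Proposition \ref{prop:step}, until its length is less than $p$. The errors incurred for one cycle add up to at most $n^{-\kappa+o(1)}\sum_{s\le2n}1/s$. If $p=2$, we have reached the identity. If $p=3$, we have reached a product of an even number of disjoint transpositions, at most $\cyc(a)$ in all. This is a product of at most $\cyc(a)$ $3$-cycles, which we remove using part 1. In both cases
\[
|\mu(a)-\mu(1)|\le\cyc(a)\,n^{-\kappa+o(1)}.
\]
The mean of $\cyc(a)$ on $G_k$ is $O(\log n)$, so
\begin{equation}\label{eq:onecoord}
\left|\E_{a\in G_k}\,\mu(a)-\mu(1)\right|\le n^{-\kappa+o(1)}.
\end{equation}

This finishes the proof if $k=1$. In general, for $1\le j\le k$, average $\Phi$ over all the variables that lie in $G_{j+1},\ldots,G_k$. The substitutions act coordinatewise by bijections, and averaging does not increase norms. So the result is an admissible function for $G_1\times\cdots\times G_j$. Applying \eqref{eq:onecoord} to it shows that the means of $\mu$ over $G_j\times\cdots\times G_k$ and over $G_{j+1}\times\cdots\times G_k$ differ by at most $n^{-\kappa+o(1)}$. Now sum over $j$.
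\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transport}]
Let $B'$ be the set of elements of $B$ with $x\in X$. In the alternating case $B'=B$. In the symmetric case, composing with the sign maps $B$ equivariantly to the nonzero classes in $H^1(\Sigma_g;\Z/2)$. The group $\Aut^+(\Gamma_g)$ is transitive on these classes, and more than half of them are nonzero on $y_2$. So in both cases $|B|\le2|B'|$.

For the function $\Phi_B$ of Lemma \ref{lem:admissible}, the identity $2t+1=2g-1$ gives
\[
\E_a\,\mu(a)=\frac{|B'|}{|G|^{2g-1}},\qquad\mu(1)=\frac{|\{\phi\in B':\phi(x_0)=1\}|}{|G|^{2g-2}}.
\]
Some orientation-preserving homeomorphism carries $x_0$ to $a_1$. So equally many elements of $B$ kill each of these curves. The theorem now follows from Corollary \ref{cor:mean} and $\zeta^G(1)=O(1)$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

The homomorphisms that kill $a_1$ are the rows $(1,u)\psi$ with $u\in G$ and $\psi\in\Hom(\Gamma_{g-1},G)$.

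\subsection{Proofs of Theorems \ref{thm:loop} and \ref{thm:sym}}

For Theorem \ref{thm:loop}, divide the homomorphisms that kill no non-separating simple closed curve into those with image in $A_n$ and the rest. Both sets are invariant, and none of their elements kills $a_1$. Apply Theorem \ref{thm:transport} to the first set with $G=A_n$, and to the second with $G=S_n$. The respective values of $\kappa$ are $\frac g2-\frac{13}6$ and $\frac g2-\frac74$. Since $|\X_{g,n}|\ge(n!)^{2g-1}$, Theorem \ref{thm:loop} follows.

For Theorem \ref{thm:sym}, let $B=\Epi(\Gamma_g,S_n)\setminus(\OO_0\cup\OO_1)$. If $(1,u)\psi\in B$, then $\langle\psi\rangle\not\supseteq A_n$ by Proposition \ref{prop:symend}. By Lemma \ref{lem:generic} and \eqref{eq:hurwitz}, there are $o((n!)^{2g-2})$ such rows. So Theorem \ref{thm:transport} gives $|B|=o((n!)^{2g-1})$.

By Lemma \ref{lem:generic}, the set $\Epi(\Gamma_g,S_n)$ differs negligibly from $\X_{g,n}\setminus\Hom(\Gamma_g,A_n)$. It therefore has density $1-4^{-g}+o(1)$ in $\X_{g,n}$, and $\omega$ is asymptotically uniform on it. Hence each of $\OO_0$ and $\OO_1$ contains a proportion $\frac12-o(1)$ of it. \qed

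\subsection{Proofs of Theorem \ref{thm:alt} and Corollary \ref{cor:four}}

For $4\le h\le g$, let $B_h$ be the set of $\psi\in\Hom(\Gamma_h,G)$ such that either $\langle\psi\rangle\ne G$, or $\psi(1,1)^{g-h}$ lies in none of the orbits $\OO_\omega$. This set is invariant under $\Aut^+(\Gamma_h)$. Put $\beta_h=|B_h|/|G|^{2h-1}$. By Proposition \ref{prop:altend} and Lemma \ref{lem:generic}, we have $\beta_4=o(1)$.

Let $h\ge5$. If $\psi\in\Hom(\Gamma_{h-1},G)\setminus B_{h-1}$, then $(1,u)\psi\approx\psi(1,1)$ for every $u$, by Lemma \ref{lem:slide}. So $(1,u)\psi\notin B_h$. Theorem \ref{thm:transport} in genus $h$ therefore gives
\[
\beta_h\le2\beta_{h-1}+o(1).
\]
By induction $\beta_g=o(1)$. Since $\omega$ is asymptotically uniform by Lemma \ref{lem:generic}, Theorem \ref{thm:alt} follows.

The first two assertions of Corollary \ref{cor:four} follow from Theorem \ref{thm:sym} and the case $k=1$ of Theorem \ref{thm:alt}. For the last assertion, observe that in both cases $\OO_0$ contains a row $(1,z_1)\cdots(1,z_g)$. This row extends over the handlebody in which the curves $a_i$ bound discs. Conversely, a homomorphism that factors through a free group lifts to $\widetilde S_n$, so it has $\omega=0$. \qed

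\subsection{Proof of Theorem \ref{thm:heegaard}}

Identify $\Sigma_g$ with the boundary of the handlebody just described, and let $f$ be the random gluing map. Let $E_m$ be the set of $\Aut(A_m)$-classes of rows $(1,z_1)\cdots(1,z_g)$ in $A_m$ with $\langle z_1,z_2\rangle=A_m$. Define $Z_m$ to be the number of $e\in E_m$ such that $e\circ f_*\in E_m$. Each such class extends over both handlebodies, and different classes have different kernels. So $Z_m$ is at most the number of normal subgroups of $\pi_1(M_L)$ with quotient $A_m$. The group $\Aut(A_m)=S_m$ acts freely on epimorphisms, so Dixon's theorem gives
\begin{equation}\label{eq:E}
|E_m|=(1+o(1))\frac{|A_m|^g}{m!}.
\end{equation}

We compute the joint factorial moments of $Z_{n+1},\ldots,Z_{n+r}$. Each of them corresponds to a list $n_1,\ldots,n_k$ of numbers between $n+1$ and $n+r$, with repetitions allowed. Let $\mathcal E$ be the set of tuples of distinct classes $e_j\in E_{n_j}$. The moment is the expected number of tuples in $\mathcal E$ that $f$ carries into $\mathcal E$. Put $G=\prod_jA_{n_j}$. By Hall's lemma, a tuple in $\mathcal E$ is represented by a row $(1,z_1)\cdots(1,z_g)$ that generates $G$, in which $z_1,z_2$ generate each factor.

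We claim that every such row lies in $\OO_0$. The argument is in the spirit of \cite{Gil}. Let $W$ be the subgroup generated by all the $z_i$ except $z_3$, and choose $w\in W$ uniformly. Suppose that $\langle z_1,z_2,wz_3\rangle\ne G$. Then its projection to some $G_i\times G_j$ is the graph of an isomorphism, and this isomorphism is determined by $z_1,z_2$.

For a given pair $i,j$ there are two possibilities. If $W$ projects into that graph, then $z_3$ does not, and neither does $wz_3$. Otherwise $W$ projects onto $G_i\times G_j$, and $wz_3$ projects into the graph with probability $1/|G_i|$. So for large $n$ there is a $w$ with $\langle z_1,z_2,wz_3\rangle=G$. By Lemma \ref{lem:slide}, we can replace $z_3$ by $wz_3$, then replace the last two pairs by $\Pi$, and then replace all other pairs by $(1,1)$. This proves the claim.

The claim also shows that $\OO_0$ is invariant under $\prod_j\Aut(A_{n_j})$. Let $\Omega$ be its quotient by this group. It is a single orbit of the mapping class group, and it contains $\mathcal E$. By Theorem \ref{thm:alt}, \eqref{eq:hurwitz} and \eqref{eq:E},
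\[
|\Omega|=(1+o(1))\prod_{j=1}^k\frac{|A_{n_j}|^{2g-1}}{2\cdot n_j!},\qquad
|\mathcal E|=(1+o(1))\prod_{j=1}^k\frac{|A_{n_j}|^{g}}{n_j!}.
\]
As $L\to\infty$, the image of $f$ in any finite quotient of the mapping class group becomes uniformly distributed. So the factorial moment tends to
\[
\frac{|\mathcal E|^2}{|\Omega|}=(1+o(1))\prod_{j=1}^k\frac{2|A_{n_j}|}{n_j!}=1+o(1).
\]
All joint factorial moments therefore tend to $1$ as $n\to\infty$, which gives convergence to independent Poisson variables of mean $1$.

Taking $r=1$ gives the bound on $p(A_n,g)$. For general $r$, the limiting probability that $Z_{n+1}=\cdots=Z_{n+r}=0$ is $e^{-r}+o(1)$. Since $r$ is arbitrary, the last assertion follows. \qed

\end{document}
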